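\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\hausdim}{\dim_{\mathbb{H}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remarksaboutresults}{Remarks on the Results}

\begin{document}

\title{Large Sets Containing Nonlinear Configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any countable family of smooth $n$-point configurations of codimension $m \leq d(n-1)$ is known to be avoided by a subset of $\RR^d$ of Hausdorff dimension $m/(n-1)$, and by a Salem set of dimension $m/(n-1/2)$. We prove that these exponents are asymptotically optimal. Every Borel set of Hausdorff dimension greater than $(m + 2\log_2 m + 8)/(n-1)$ contains $n$ distinct points satisfying $m$ independent polynomial equations over $\QQ$. The threshold drops to $(m+1)/(n-1)$ when this number is an integer. A set of dimension $s$ contains $n$ points whose coordinates have transcendence degree at most $(d-s)n + O(\log n)$, and the main term is sharp even for Salem sets. For fixed $m$ and $k$, we also show that a prevalent $C^k$ map into $\RR^m$ sends every product of $n$ sets of dimension greater than $(1+o(1))m/n$ onto a set with nonempty interior. None of these dimension thresholds depends on $d$.
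\end{abstract}

\maketitle

\section{Introduction}

A recurring question in geometric measure theory is how much dimension a set needs before it must contain a given finite configuration. A set $E \subset \RR^d$ is said to \emph{avoid} a set $Z \subset (\RR^d)^n$ if no $n$-tuple of distinct points of $E$ lies in $Z$. There are general constructions of large avoiding sets which use nothing about $Z$ beyond its dimension. One might expect much larger sets to exist when $Z$ is smooth or algebraic. In this paper we show that, in general, they do not.

For $1 \leq k \leq \infty$, call $Z$ a \emph{$C^k$ pattern of codimension $m$} if it is a countable union of $C^k$ submanifolds of $\RR^{dn}$ of codimension $m$. For $n \geq 2$ and $1 \leq m \leq d(n-1)$, set
\[ \beta_k(d,n,m) = \inf_Z\ \sup \{ \hausdim(E) : E \subset [0,1]^d \text{ is Borel and avoids } Z \}, \]
where $Z$ ranges over all such patterns. This is the best exponent that an avoidance theorem for $C^k$ patterns can have, and it is nondecreasing in $k$. Define $\beta_k^{\mathbb{F}}(d,n,m)$ in the same way using Fourier dimension, so that $\beta_k^{\mathbb{F}} \leq \beta_k$. The known lower bounds are
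\begin{equation} \label{lower}
    \beta_k(d,n,m) \geq \frac{m}{n-1} \qquad\text{and}\qquad \beta_k^{\mathbb{F}}(d,n,m) \geq \frac{m}{n-1/2}.
\end{equation}
The first is due to Fraser and Pramanik \cite{FP} and, in the generality stated, to Denson, Pramanik and Zahl \cite[Theorem 1]{DPZ}. The second is due to Denson \cite[Theorem 1.1]{Denson}. His sets are \emph{Salem}, meaning that their Fourier and Hausdorff dimensions agree, and he obtains the larger dimension $d/(n-3/4)$ for nondegenerate smooth equations $x_n = f(x_1,\dots,x_{n-1})$.

Much less is known from above. Fraser and Pramanik observe that their bound is attained in the extreme case $m = d(n-1)$, and that particular patterns allow much more. For instance, M\'ath\'e \cite{Mathe} avoids all rational polynomials of degree at most $r$ with a set of dimension $d/r$, whatever the value of $n$. General criteria which force configurations go back to Mattila and Sj\"olin \cite{MS}, and were developed by Greenleaf, Iosevich and Taylor \cite{GIT1,GIT2}, whose thresholds exceed $d/2$; see \cite{Pham} for recent work. The solutions of the Erd\H{o}s--Volkmann ring problem by Edgar and Miller \cite{EM1,EM2} and Bourgain \cite{Bourgain} show that every Borel set of reals with positive dimension satisfies some algebraic relation. Under the stronger hypothesis of Fourier dimension greater than $2/n$, K\"orner \cite{Korner} and Liang and Pramanik \cite{LP} find a linear relation among $n$ points. To our knowledge, no upper bound asymptotic to \eqref{lower} was known for smooth patterns away from the extreme case.

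We now state the three main results. For $x \in \RR^N$, put
\[ \rho(x) = N - \trdeg_{\QQ} \QQ(x). \]
This is the largest number of rational polynomials which vanish at $x$ and have linearly independent gradients there. Hence
\[ Z_m = \{ x \in \RR^{dn} : \rho(x) \geq m \} \]
is a $C^\infty$ pattern of codimension $m$ (see Section \ref{notation}). The first theorem has the simplest proof, and the second is obtained by iterating that proof.

\begin{theorem} \label{thmA}
    Let $\ell \geq 1$ and $n \geq v \geq 1$ be integers, and let $E \subset \RR^d$ be a Borel set with $\hausdim(E) > \ell/v$. Then there are distinct $x_1,\dots,x_n \in E$ with
    \[ \rho(x_1,\dots,x_n) \geq (\lfloor n/v \rfloor - 1) \ell - 1. \]
    In particular, $\hausdim(E) > \ell$ forces $(n-1)\ell - 1$ independent relations.
\end{theorem}

The last statement is within one relation of the truth for every $n \geq 2$ and $\ell < d$. Indeed, by \eqref{lower} there is a set of dimension greater than $\ell$ in which no $n$ distinct points satisfy $(n-1)\ell + 1$ relations. For arbitrary dimensions we lose a logarithmic number of relations. Write $\{s\}$ for the fractional part of $s$.

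\begin{theorem} \label{thmB}
    Let $n \geq 2$, and let $E \subset \RR^d$ be a Borel set with $\hausdim(E) > s \geq 0$. Then there are distinct $x_1,\dots,x_n \in E$ with
    \[ \rho(x_1,\dots,x_n) \geq (n-1)s - 2 - 2 \log_2 \max \big( 2, (n-1)\{s\} \big). \]
\end{theorem}

These two theorems match the first bound in \eqref{lower} asymptotically when the codimension is large. When it is bounded, they give the correct order $1/n$ but lose a constant factor. The third theorem removes that factor for patterns of any finite smoothness. It also shows that patterns which are this hard to avoid are typical.

\begin{theorem} \label{thmC}
    Let $d,m,k$ be positive integers and let $n > 9km^2$. There is a random $C^k$ map $g: \RR^{dn} \to \RR^m$, whose $C^k$ norm on $[0,1]^{dn}$ is bounded by a constant, with the following property. For each Lipschitz map $f_0: [0,1]^{dn} \to \RR^m$, almost surely the map $f = f_0 + g$ is such that $f(E_1 \times \dots \times E_n)$ has nonempty interior simultaneously for all Borel sets $E_1,\dots,E_n \subset [0,1]^d$ with
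    \[ \min_a \hausdim(E_a) > \frac{m}{n - 3\sqrt{kn}}. \]
\end{theorem}

In Section \ref{applications} we combine these results to show that, for each finite $k$,
\[ \beta_k(d,n,m) = (1 + o(1)) \frac{m}{n-1} \qquad \text{as } m + n \to \infty, \]
uniformly in $d$. The same formula holds for $k = \infty$ as $m \to \infty$.

\begin{remarksaboutresults}\normalfont
\
\begin{enumerate}[leftmargin=*]
    \item[1.] Theorems \ref{thmA} and \ref{thmB} start from an idea of Edgar and Miller \cite{EM1,EM2}, who project a Cartesian power of $E$ onto a set of positive measure. The projection depends on $E$, so its coefficients have to be eliminated, and each independent coefficient costs one relation. We use a \emph{restricted} projection theorem, due to Jeon and Oh \cite{JO} following Gan, Guo and Wang \cite{GGW}, so that there is only one coefficient to eliminate. All the points then share one projection and, up to rational translations, one value of it.

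    \item[2.] In Theorem \ref{thmC}, about $\sqrt{2kn}$ of the points select an affine map, which is applied to the other points. Replacing a uniformly random parameter by a short seed through a union bound is a standard device in the theory of pseudorandomness, as is the halving recursion in Section \ref{elimination}; see \cite{Vadhan}. Shmerkin and Suomala \cite{SS} use concentration and union bounds to find families of patterns in a random set. Here the pattern is random and the set is arbitrary.

    \item[3.] The law of $g$ does not depend on $f_0$, and the proof shows that the conclusion of Theorem \ref{thmC} is \emph{prevalent} in $C^k([0,1]^{dn},\RR^m)$ in the sense of \cite{HSY}. Applying the theorem to $f_0/\varepsilon$ shows that $g$ may be replaced by $\varepsilon g$, so the conclusion holds on a dense set of maps.

    \item[4.] We do not find the exact value of $\beta_k(d,n,m)$ for fixed parameters. Nor do we know whether Theorem \ref{thmC} has a $C^\infty$ analogue. For $m = 1$ and $n \geq 3$ our results give
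    \[ \frac{1}{n-1} \leq \beta_\infty(d,n,1) \leq \frac{1}{\lfloor n/3 \rfloor}. \]
\end{enumerate}
\end{remarksaboutresults}

\section{Notation} \label{notation}

\begin{itemize}[leftmargin=*]
    \item We write $|X|$ for Lebesgue measure. The notation $A \lesssim B$ means $A \leq CB$, where $C$ may depend on parameters that have been fixed, but not on the scale under consideration. The \emph{spectrum} of a function is the support of its Fourier transform.

    \item Suppose $\rho(x) \geq m$. Choose a transcendence basis of $\QQ(x)$ among the coordinates of $x$, and choose $m$ further coordinates. Their minimal polynomials over the basis, with denominators cleared, form a rational polynomial map $F$ into $\RR^m$ with $F(x) = 0$. The Jacobian of $F$ at $x$ in these $m$ coordinates is diagonal and invertible. Conversely, suppose that a rational polynomial map $F$ has $F(x) = 0$ and that $DF(x)$ has rank $m$. The derivations of $\QQ(x)$ embed in the kernel of $DF(x)$, so $\rho(x) \geq m$. Thus $Z_m$ is a countable union of real analytic manifolds of codimension $m$.

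    For a nonempty set $X \subset \RR^N$ we put $\rho(X) = \max_{x \in X} \rho(x)$. Appending coordinates to a point never decreases $\rho$.

    \item We use the following standard facts \cite[Chapter 8]{Mattila}. Compact sets satisfy $\hausdim(X \times Y) \geq \hausdim(X) + \hausdim(Y)$. If $E$ is Borel and $\hausdim(E) > s > 0$, then a compact subset of $E$ supports a probability measure $\mu$ with
    \[ \mu(B_r(x)) \lesssim r^s \qquad\text{and}\qquad I_s(\mu) = \iint |x-y|^{-s}\, d\mu(x)\, d\mu(y) < \infty. \]
    Restricting such measures to disjoint balls shows that a Borel set of dimension greater than $s \geq 0$ contains any finite number of disjoint compact sets of dimension greater than $s$.

    \item For a closed cube $Q \subset \RR^D$ and $0 < \gamma < D$, let $\Gamma \subset Q$ be the limit set of dyadic fractal percolation with retention probability $2^{-\gamma}$. \emph{Hawkes' theorem} (\cite{Hawkes}, \cite[Theorem 9.5]{MP}) says the following about a compact set $X \subset Q$. If $\hausdim(X) < \gamma$, then $X \cap \Gamma = \emptyset$ almost surely. If $\hausdim(X) > \gamma + a$ with $a > 0$, then $\hausdim(X \cap \Gamma) > a$ with positive probability.

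    \item Let $S$ be a real function of finitely many independent random variables, which changes by at most $c_z$ when only the variable with index $z$ is changed. \emph{McDiarmid's inequality} \cite{McD} states that
    \[ \PP(S \geq \EE S + t) \leq \exp \Big( -2t^2 \Big/ \sum_z c_z^2 \Big) \qquad (t > 0). \]
\end{itemize}

\section{Applications of the Results} \label{applications}

\subsection{Optimality of the Avoidance Exponents}

\begin{theorem} \label{optimal}
    For $n \geq 2$ and $1 \leq m \leq d(n-1)$,
    \begin{equation} \label{upper}
        \frac{m}{n-1} \leq \beta_\infty(d,n,m) \leq \min \left( \left\lceil \frac{m+1}{n-1} \right\rceil, \frac{m + 2\log_2 m + 8}{n-1} \right).
    \end{equation}
    For each finite $k$ we have, uniformly in the remaining parameters,
    \begin{align*}
        \beta_k(d,n,m) &= (1+o(1))\, m/(n-1) &&\text{as } m + n \to \infty, \\
        \beta^{\mathbb{F}}_k(d,n,m) &= (1+o(1))\, m/(n-1) &&\text{as } n \to \infty.
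    \end{align*}
\end{theorem}
\begin{proof}
    All the lower bounds follow from \eqref{lower}. For the upper bounds in \eqref{upper} we use the pattern $Z_m$. The first is Theorem \ref{thmA} with $v = 1$. For the second, define $s$ by $(n-1)s = m + 2\log_2 m + 8$, a quantity which is at most $9m$. In any Borel set of dimension greater than $s$, Theorem \ref{thmB} gives $n$ distinct points with
    \[ \rho \geq m + 2\log_2 m + 6 - 2\log_2(9m) > m-1. \]
    Since $\rho$ is an integer, this tuple lies in $Z_m$.

    Now fix $k$ and $\varepsilon > 0$. By \eqref{upper}, there is $m_0$ such that $\beta_k \leq (1+\varepsilon)m/(n-1)$ whenever $m \geq m_0$. Suppose instead that $m < m_0$ and $n > 9km_0^2$. Apply Theorem \ref{thmC} with $f_0$ a large multiple of a linear surjection, so that $f$ is a submersion on a neighborhood $U$ of $[0,1]^{dn}$. Then $U \cap f^{-1}(\QQ^m)$ is a $C^k$ pattern of codimension $m$. A Borel set $E \subset [0,1]^d$ of dimension greater than $m/(n - 3\sqrt{kn})$ has $n$ disjoint compact subsets with the same property. The image of their product meets $\QQ^m$, so $E$ does not avoid the pattern. Hence $\beta_k \leq m/(n - 3\sqrt{kn})$, which is at most $(1+\varepsilon)m/(n-1)$ for large $n$. Finally, recall that $\beta_k^{\mathbb{F}} \leq \beta_k$.
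\end{proof}

The equations considered in \cite[Theorem 1.2]{Denson} have a special form. At any finite smoothness, this form does not make them asymptotically easier to avoid.

\begin{theorem}
    Let $n > 9kd^2$. There is a countable family of $C^k$ maps $h$, from open subsets of $\RR^{d(n-1)}$ to $\RR^d$, with every partial derivative $D_{x_a} h$ invertible, such that the following holds. Every Borel set $E \subset [0,1]^d$ with $\hausdim(E) > d/(n - 3\sqrt{kn})$ contains distinct points solving one of the equations $x_n = h(x_1,\dots,x_{n-1})$.
\end{theorem}
\begin{proof}
    In the preceding argument take $m = d$ and $f_0 = \lambda (x_1 + \dots + x_n)$, with $\lambda$ so large that each $D_{x_a} f$ is invertible near the cube. By the implicit function theorem, the rational level sets of $f$ in the cube are covered by countably many graphs $x_n = h(x_1,\dots,x_{n-1})$, where $D_{x_a} h = -(D_{x_n} f)^{-1} D_{x_a} f$.
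\end{proof}

\subsection{Algebraic Dependence}

Two cases of Theorem \ref{thmA} deserve mention. With $\ell = 1$ and $n = 3v$, it says that \emph{every Borel set of reals with dimension greater than $1/v$ contains $3v$ distinct algebraically dependent numbers}. By \eqref{lower}, the linear dependence on $v$ is optimal. With $\ell = n = 2$ and $v = 1$, it says that \emph{every Borel set in $\RR^d$ with dimension greater than $2$ contains two distinct points whose $2d$ coordinates are algebraically dependent}, however large $d$ may be. For comparison, quadratic relations can be avoided in dimension $d/2$ \cite{Mathe}.

When the number of points is large we obtain a sharp rate. For an infinite set $E \subset \RR^d$, let $\tau_n(E)$ be the least transcendence degree of a field generated by the coordinates of $n$ distinct points of $E$.

\begin{theorem}
    Let $0 < s \leq d$. Every Borel set $E \subset \RR^d$ of Hausdorff dimension $s$ satisfies
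    \[ \tau_n(E) \leq (d-s)n + 2\log_2 n + s + 2 \qquad \text{for all } n \geq 2. \]
    There is a compact Salem set $E \subset \RR^d$ of dimension $s$ with $\tau_n(E) > (d-s)n$ for all $n \geq 2$.
\end{theorem}
\begin{proof}
    For the first claim, apply Theorem \ref{thmB} with exponents increasing to $s$. For the second, put $m_n = \lceil (n-1/2)s \rceil \leq dn$. The pattern $Z_{m_n} \subset \RR^{dn}$ is invariant under integer translations, and it is a countable union of compact sets of Minkowski dimension at most $dn - m_n$. By \cite[Theorem 1.1]{Denson}, a generic element of the complete metric space $\mathcal{X}_s$ defined there is a Salem subset of the torus, of dimension $s$, which avoids $Z_{m_n}$. This space does not depend on $n$, so one set works for every $n$. Localize it to a small cube and lift it to $\RR^d$ (see Remark 5 in the introduction of \cite{Denson}). Any $n$ distinct points of the resulting set have $\rho \leq m_n - 1 < ns$.
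\end{proof}

\section{Slicing Along a Curve of Projections} \label{slicing}

Let $1 \leq \ell < D$ be integers. Associate with $x = (x_0,\dots,x_{D-1}) \in \RR^D$ the polynomial $p_x(t) = \sum_j x_j t^j / j!$, and define $\pi_t: \RR^D \to \RR^\ell$ by
\[ \pi_t(x) = \big( p_x(t), p_x'(t), \dots, p_x^{(\ell-1)}(t) \big). \]
We use the same symbol for different values of $D$. The entries of $\pi_t$ lie in $\QQ[t]$, so they have transcendence degree at most one, however large $D$ and $\ell$ are. Even so, these maps satisfy the conclusion of Marstrand's projection theorem.

\begin{theorem}[Jeon and Oh \cite{JO}] \label{projection}
    If $X \subset \RR^D$ is compact and $\hausdim(X) > \ell$, then $|\pi_t(X)| > 0$ for almost every $t \in [0,1]$.
\end{theorem}

Jeon and Oh treat projections onto the osculating spaces of any nondegenerate curve, and Theorem \ref{projection} is the case of the moment curve. For completeness, the appendix gives a short proof of this case. We need a version which also controls the fibers, and we obtain it by the usual method of intersecting with a random set.

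\begin{lemma} \label{slices}
    Let $X \subset \RR^D$ be compact with $\hausdim(X) > \alpha \geq \ell$. For almost every $t \in [0,1]$ there is a set $U \subset \RR^\ell$ of positive measure such that
    \[ \hausdim(X \cap \pi_t^{-1}(u)) > \alpha - \ell \qquad \text{for all } u \in U. \]
\end{lemma}
\begin{proof}
    Choose $\gamma$ with $\alpha - \ell < \gamma < \hausdim(X) - \ell$, and let $\Gamma$ be the corresponding percolation set in a cube containing $X$. The condition $u \in \pi_t(X \cap \Gamma)$ is closed in the triple $(\Gamma,t,u)$. Hence
    \[ \omega(t,u) = \PP \big( u \in \pi_t(X \cap \Gamma) \big) \]
    is measurable, and Fubini's theorem applies. By Hawkes' theorem, $\hausdim(X \cap \Gamma) > \ell$ with positive probability. So for each $T \subset [0,1]$ of positive measure, Theorem \ref{projection} gives
    \[ \int_T \int_{\RR^\ell} \omega(t,u)\, du\, dt = \EE \int_T |\pi_t(X \cap \Gamma)|\, dt > 0. \]
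    It follows that $U = \{ u : \omega(t,u) > 0 \}$ has positive measure for almost every $t$. If $u \in U$, the compact set $X \cap \pi_t^{-1}(u)$ meets $\Gamma$ with positive probability. By Hawkes' theorem again, its dimension is at least $\gamma$.
\end{proof}

\section{Eliminating Parameters for Algebraic Patterns} \label{elimination}

In this section we prove Theorems \ref{thmA} and \ref{thmB}. Suppose that we slice $b$ sets by fibers of $\pi_t$. This imposes $b\ell$ equations. If all the fibers are defined over one field of transcendence degree at most $\ell + 1$, then at least $b\ell - \ell - 1$ relations over $\QQ$ remain. The next lemma arranges this, and keeps track of the dimension left in the slices.

\begin{lemma} \label{eliminate}
    Let $\ell \geq 1$ be an integer. For $1 \leq i \leq b$, let $X_i \subset \RR^{D_i}$ be compact with $\hausdim(X_i) > \alpha_i \geq \ell$. Then there are compact sets $Y_i \subset \RR^{D_i - \ell}$ with $\hausdim(Y_i) > \alpha_i - \ell$ such that
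    \[ \rho(X_1 \times \dots \times X_b \times W) \geq \rho(Y_1 \times \dots \times Y_b \times W) + (b-1)\ell - 1 \]
    for every nonempty $W \subset \RR^N$ and every $N \geq 0$.
\end{lemma}
\begin{proof}
    Note that $D_i > \ell$. Choose one $t$ for which Lemma \ref{slices} applies to every $X_i$, and let $U_1,\dots,U_b$ be the resulting sets. By the Lebesgue density theorem, each set $U_i + \QQ^\ell$ has full measure in $\RR^\ell$. So there are $u \in \RR^\ell$ and $q_1,\dots,q_b \in \QQ^\ell$ with $u + q_i \in U_i$ for every $i$.

    The equations $\pi_t(x) = u + q_i$ are triangular in $x_0,\dots,x_{\ell-1}$, with ones on the diagonal. Deleting these $\ell$ coordinates is therefore an affine bijection from the fiber $\pi_t^{-1}(u + q_i)$ onto $\RR^{D_i - \ell}$, and the inverse map has coefficients in $\QQ(t,u)$. Let $Y_i$ be the image of $X_i \cap \pi_t^{-1}(u+q_i)$ under this bijection. Then $Y_i$ is compact and $\hausdim(Y_i) > \alpha_i - \ell$.

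    Any $y \in Y_1 \times \dots \times Y_b \times W$ lifts to a point $x \in X_1 \times \dots \times X_b \times W$ with $\QQ(x) \subset \QQ(y,t,u)$. The point $x$ has $b\ell$ more coordinates than $y$, and its transcendence degree exceeds that of $y$ by at most $\ell + 1$. Thus $\rho(x) \geq \rho(y) + b\ell - \ell - 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
    Choose disjoint compact sets $E_1,\dots,E_n \subset E$ of dimension greater than $\ell/v$. Form $b = \lfloor n/v \rfloor$ disjoint groups of $v$ of these sets. Let $X_1,\dots,X_b$ be the products over the groups, and let $W$ be the product of the remaining sets. Each $X_i$ has dimension greater than $\ell$. Since $\rho \geq 0$, Lemma \ref{eliminate} gives $\rho(E_1 \times \dots \times E_n) \geq (b-1)\ell - 1$.
\end{proof}

That argument makes no use of the sets $Y_i$. Each of them may be too small to slice again, but their products are not. At the cost of two relations, we can convert about half of the remaining dimension into equations.

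\begin{lemma} \label{halving}
    Let $X_1,\dots,X_N$ be compact subsets of Euclidean spaces with $\hausdim(X_i) > \alpha_i$, where $0 \leq \alpha_i < 1$. If $T = \sum_i \alpha_i$, then
    \[ \rho(X_1 \times \dots \times X_N) \geq T - 1 - 2\log_2 \max(2,T-1). \]
\end{lemma}
\begin{proof}
    We use induction on $\lceil T \rceil$. If $T \leq 5$ the right side is not positive, because $y \leq 2\log_2 y$ for $2 \leq y \leq 4$. So assume $T > 5$.

    Go through the indices in order, closing a group as soon as its exponents sum to at least one. This produces $b$ groups with sums in $[1,2)$, and possibly one more group with sum less than one. In particular, $b > (T-1)/2 > 2$. Replace each group by the product of its sets, whose dimension exceeds the sum of the exponents in the group.

    Apply Lemma \ref{eliminate} with $\ell = 1$ to the first $b$ products, taking $W$ to be the remaining product if there is one. We obtain a new family of compact sets, whose exponents lie in $[0,1)$ and have sum $T' = T - b$. Since $\max(2,T'-1) \leq (T-1)/2$, the induction hypothesis gives
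    \begin{align*}
        \rho(X_1 \times \dots \times X_N) &\geq (b-2) + T' - 1 - 2\log_2 \frac{T-1}{2} \\
        &= T - 1 - 2\log_2(T-1). \qedhere
    \end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
    Write $s = \ell + \sigma$ with $\sigma = \{s\}$, and choose disjoint compact sets $E_1,\dots,E_n \subset E$ of dimension greater than $s$. There are compact sets $Y_1,\dots,Y_n$ of dimension greater than $\sigma$ such that
    \[ \rho(E_1 \times \dots \times E_n) \geq \rho(Y_1 \times \dots \times Y_n) + (n-1)\ell - 1. \]
    For $\ell \geq 1$ this is Lemma \ref{eliminate}, and for $\ell = 0$ we take $Y_i = E_i$. Lemma \ref{halving}, with $T = n\sigma$, shows that the right side is at least
    \[ (n-1)\ell + n\sigma - 2 - 2\log_2 \max(2, n\sigma - 1). \]
    The theorem follows because $n\sigma - 1 \leq (n-1)\sigma \leq n\sigma$.
\end{proof}

\section{Random Patterns of Finite Smoothness} \label{random}

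We turn to Theorem \ref{thmC}. Put $y = \lceil \sqrt{2kn} \rceil$, $n_2 = y - k$ and $n_1 = n - n_2$. The assumption $n > 9km^2$ gives $4km < y < n$. Hence the number
\[ \alpha_0 = m\, \frac{n_2 + k}{n_2 - k} = m + \frac{2km}{y - 2k} \]
lies in $(m,m+1)$. Moreover,
\[ \frac{m n_1}{\alpha_0} = n + 3k - y - \frac{2kn}{y} - \frac{2k^2}{y} \geq n - 2\sqrt{2kn} > n - 3\sqrt{kn} > 0. \]
We may therefore fix $\alpha \in (\alpha_0,m+1)$ such that
\[ s = \frac{\alpha}{n_1} < \frac{m}{n - 3\sqrt{kn}}. \]
The inequality $\alpha > \alpha_0$ allows us to fix $\delta$ with
\begin{equation} \label{delta}
    \frac{k}{n_2} < \delta < \frac{\alpha - m}{\alpha + m}.
\end{equation}

Write points of $\RR^{dn}$ as $(x,w)$, with $x \in \RR^{dn_1}$ and $w \in \RR^{dn_2}$. Fix a smooth function $\psi$ supported in $(-1,2)^{dn_2}$ and equal to one on $[0,1]^{dn_2}$. For $i \geq 1$ and $z \in \ZZ^{dn_2}$, let $A_{i,z}$ be an $m \times dn_1$ matrix and $b_{i,z}$ a vector in $\RR^m$, with all entries independent and uniformly distributed in $[-1,1]$. Set $\eta_i = i^{-2} 2^{-ki}$ and
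\begin{equation} \label{defg}
    g(x,w) = \sum_{i \geq 1} \eta_i \sum_z \psi(2^i w - z) \big( A_{i,z} x + b_{i,z} \big).
\end{equation}
For each $i$ the supports of the bump functions have bounded overlap, and $\sum \eta_i 2^{ki} < \infty$. So $g$ is $C^k$, with a deterministic bound on its $C^k$ norm over the unit cube. Fix a Lipschitz map $f_0$ and let $f = f_0 + g$. Fix also a ball $B \subset \RR^m$ which contains the closed $1$-neighborhood of $f([0,1]^{dn})$ for every outcome.

There are too many sets $E_a$ for a union bound, even at a single scale. We therefore test $f$ only on finite sets, which have about $2^{sj}$ points at scale $2^{-j}$. Let $N_j = \lceil 2^{sj} \rceil$. A \emph{$j$-sample} is an array $P = (p_{a,r})$ of points of $[0,1]^d$, where $1 \leq a \leq n$ and $1 \leq r \leq N_j$. Each row has an empirical measure $N_j^{-1} \sum_r \delta_{p_{a,r}}$. Let $\mu_P$ be the product of the first $n_1$ of these measures, and $\nu_P$ the product of the last $n_2$. The \emph{energy} of $P$ is
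\[ \mathcal{I}_j(P) = \prod_{a = 1}^n \Big( N_j^{-2} \sum_{r,r'} \big( 2^{-j} + |p_{a,r} - p_{a,r'}| \big)^{-s} \Big). \]
Every factor is $\gtrsim 1$. Consequently $\mathcal{I}_j(P) \gtrsim 1$, and
\begin{equation} \label{energies}
\begin{split}
    \iint (2^{-j} + |x - x'|)^{-\alpha}\, d\mu_P(x)\, d\mu_P(x') &\lesssim \mathcal{I}_j(P), \\
    \iint (2^{-j} + |w - w'|)^{-n_2 s}\, d\nu_P(w)\, d\nu_P(w') &\lesssim \mathcal{I}_j(P).
\end{split}
\end{equation}

Fix a smooth probability density $\phi$ supported in the unit ball of $\RR^m$, and let $\phi_j(q) = 2^{jm} \phi(2^j q)$. For any sample $P$, define
\[ H_j(P,w,q) = \int \phi_j(q - f(x,w))\, d\mu_P(x), \qquad \Delta_j = H_{j+1} - H_j. \]
As a function of $q$, each $H_j$ is a probability density supported in $B$. We measure the change between consecutive scales by
\begin{equation} \label{defS}
    S_j(P,q) = \int \Big( \min \big( 1,|\Delta_j(P,w,q)| \big) + \| \Delta_j(P,w,\cdot) \|_{L^1} \Big)\, d\nu_P(w).
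\end{equation}
The integrand takes values in $[0,3]$. The following estimate, proved in the next section, is the only place where the randomness of $f$ is used.

\begin{lemma} \label{uniform}
    There is $c > 0$ such that almost surely, for all sufficiently large $j$,
    \begin{equation} \label{good}
        S_j(P,q) \leq 2^{-cj}\, \mathcal{I}_j(P)^{1/2} \qquad \text{for every $j$-sample $P$ and every $q \in B$}.
    \end{equation}
\end{lemma}

To pass from samples to arbitrary sets, we do not need a sample to approximate the underlying measure well. We use a concave functional instead, whose expectation can only increase when the sample is enlarged.

\begin{proof}[Proof of Theorem \ref{thmC}]
    Fix an outcome $f$ for which \eqref{good} holds for all large $j$. Let $E_1,\dots,E_n$ be as in the theorem, and choose probability measures $\mu_a$ supported on compact subsets of $E_a$, with $I_s(\mu_a) < \infty$. Let $\nu$ be the product of the last $n_2$ of these measures. Let $P_j$ be a random $j$-sample with independent entries, those in row $a$ having law $\mu_a$. In this proof, expectations refer only to these samples.

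    Separating the diagonal terms in the energy gives
    \[ \EE\, \mathcal{I}_j(P_j) \leq \prod_a \big( I_s(\mu_a) + 2^{sj}/N_j \big) \lesssim 1. \]
    So there is a constant $C$ such that
    \begin{equation} \label{meanS}
        \EE\, S_j(P_j,q) \leq C 2^{-cj} \qquad \text{for all $q \in B$ and all large $j$}.
    \end{equation}
    Choose $j_0$ so that \eqref{meanS} holds for $j \geq j_0$ and $C \sum_{j \geq j_0} 2^{-cj} \leq 1/2$. Put $\Lambda = \max(1, \| \phi_{j_0} \|_\infty)$ and
    \[ \Phi_j(q) = \EE \int \min \big( \Lambda, H_j(P_j,w,q) \big)\, d\nu(w). \]
    Each $\Phi_j$ is continuous and supported in $B$. By the choice of $\Lambda$, we have $\int \Phi_{j_0} = 1$.

    Consider all arrays $P'$ obtained by keeping $N_j$ entries from each row of $P_{j+1}$, with the choice made separately in each row. Each such array has the law of $P_j$, and the average of the measures $\mu_{P'}$ is $\mu_{P_{j+1}}$. Since $H_{j+1}$ is linear in the measure and $\min(\Lambda,\cdot)$ is concave,
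    \[ \Phi_{j+1}(q) \geq \EE \int \min \big( \Lambda, H_{j+1}(P_j,w,q) \big)\, d\nu(w). \]
    For $h,h' \geq 0$ we have $|\min(\Lambda,h) - \min(\Lambda,h')| \leq \min(\Lambda,|h-h'|)$. Also, the random measure $\nu_{P_j}$ has mean $\nu$ and is independent of $\mu_{P_j}$. Hence
    \[ \Phi_{j+1}(q) \geq \Phi_j(q) - \EE \int \min \big( \Lambda, |\Delta_j(P_j,w,q)| \big)\, d\nu_{P_j}(w). \]
    We now apply \eqref{meanS}, using each of the two terms in \eqref{defS} in turn. For $j \geq j_0$ this gives
    \begin{equation} \label{steps}
        \Phi_{j+1}(q) \geq \Phi_j(q) - C \Lambda 2^{-cj} \qquad\text{and}\qquad \int \Phi_{j+1} \geq \int \Phi_j - C 2^{-cj}.
    \end{equation}

    The second inequality shows that $\int \Phi_j \geq 1/2$ for all $j \geq j_0$. Choose $j_1 \geq j_0$ with $C\Lambda \sum_{j \geq j_1} 2^{-cj} \leq 1/(4|B|)$. The open set
    \[ U = \{ q : \Phi_{j_1}(q) > 1/(4|B|) \} \]
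    is nonempty. If $q \in U$, the first inequality in \eqref{steps} shows that $\Phi_j(q) > 0$ for every $j \geq j_1$. So for every such $j$, the point $q$ is within $2^{-j}$ of the compact set $f(\supp \mu_1 \times \dots \times \supp \mu_n)$. Thus $U \subset f(E_1 \times \dots \times E_n)$.
\end{proof}

\section{Expectation and Concentration Bounds}

It remains to prove Lemma \ref{uniform}. From now on, probabilities refer to the coefficients in \eqref{defg}. At scale $2^{-j}$ we use the randomness of a single level $i$. This level must be coarse enough that its amplitude $\eta_i$ makes $S_j$ small on average. It must also be fine enough that many independent coefficients contribute to $S_j$. These two requirements correspond to the two inequalities in \eqref{delta}.

Let $\Sigma_i$ be the $\sigma$-algebra generated by the coefficients at all levels other than $i$.

\begin{lemma} \label{expectation}
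    For all $i,j \geq 1$, every $j$-sample $P$ and every $q \in B$,
    \[ \EE \big( S_j(P,q) \mid \Sigma_i \big) \lesssim \Big( \eta_i^{-(\alpha + m)}\, 2^{-(\alpha - m)j}\, \mathcal{I}_j(P) \Big)^{1/2}. \]
\end{lemma}
\begin{proof}
    It suffices to prove this bound for the integrand in \eqref{defS} at a fixed $w$. Choose $z$ with $\psi(2^i w - z) = 1$, and condition on every coefficient except $(A,b) = (A_{i,z},b_{i,z})$. Writing $\eta = \eta_i$, we then have
    \[ f(x,w) = f_1(x) + \eta(Ax + b) \]
    for a fixed function $f_1$. Abbreviate $\Delta = \Delta_j(P,w,\cdot)$, and put $\theta(\xi) = \widehat{\phi}(\xi/2) - \widehat{\phi}(\xi)$. Plancherel's theorem gives
    \[ \| \Delta \|_2^2 = \int |\theta(2^{-j}\xi)|^2 \left| \int e^{-2\pi \mathrm{i}\, \xi \cdot (f_1(x) + \eta Ax)}\, d\mu_P(x) \right|^2 d\xi. \]
    To average over $A$, majorize its density by a fixed smooth function $\chi$ of compact support, and expand the square. The result is
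    \[ \EE \| \Delta \|_2^2 \leq \int |\theta(2^{-j}\xi)|^2 \iint \big| \widehat{\chi} \big( \eta\, \xi \otimes (x - x') \big) \big|\, d\mu_P(x)\, d\mu_P(x')\, d\xi. \]
    Since $\widehat{\chi}$ decays rapidly and $\eta \leq 1$,
    \begin{align*}
        \big| \widehat{\chi} \big( \eta\, \xi \otimes (x - x') \big) \big| &\lesssim (1 + \eta |\xi| |x - x'|)^{-\alpha} \\
        &\leq \eta^{-\alpha} \min(|\xi|,2^j)^{-\alpha} (2^{-j} + |x - x'|)^{-\alpha}.
    \end{align*}
    The function $\theta$ is Schwartz and vanishes at the origin, and $\alpha < m+2$. So the integral $\int |\theta(\xi)|^2 \min(|\xi|,1)^{-\alpha}\, d\xi$ is finite. Rescaling and using \eqref{energies}, we obtain
    \begin{equation} \label{L2}
        \EE \| \Delta \|_2^2 \lesssim \eta^{-\alpha}\, 2^{-(\alpha - m)j}\, \mathcal{I}_j(P).
    \end{equation}

    The variable $b$ only translates $\Delta$, by the vector $\eta b$. Averaging over $b$ first therefore gives $\EE |\Delta(q)|^2 \leq \eta^{-m} \EE \| \Delta \|_2^2$. Also $\| \Delta \|_1 \lesssim \| \Delta \|_2$, because $\Delta$ is supported in $B$. The lemma now follows from \eqref{L2} and the Cauchy--Schwarz inequality.
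\end{proof}

\begin{proof}[Proof of Lemma \ref{uniform}]
    By \eqref{delta}, we can choose $c \in (0,1/2)$ with
    \begin{equation} \label{choicec}
        4c < \alpha - m - \delta(\alpha + m) \qquad\text{and}\qquad s' := \delta n_2 s/k - 4c > s.
    \end{equation}
    Given $j$, put $i = \lceil \delta j/k \rceil$. Then $1 \leq i \leq j$ and $\eta_i \gtrsim j^{-2} 2^{-\delta j}$. Fix a $j$-sample $P$ and a point $q \in B$. Lemma \ref{expectation} and \eqref{choicec} show that
    \[ \EE \big( S_j(P,q) \mid \Sigma_i \big) \leq 2^{-2cj}\, \mathcal{I}_j(P)^{1/2} \]
    once $j$ exceeds a deterministic constant which does not depend on $P$ or $q$.

    Given $\Sigma_i$, the quantity $S_j(P,q)$ is a function of finitely many of the independent pairs $(A_{i,z},b_{i,z})$. Changing the pair with index $z$ affects the integrand in \eqref{defS} only when $w$ lies in the cube $Q_z = 2^{-i}(z + [-1,2]^{dn_2})$. So it changes $S_j(P,q)$ by at most $3\nu_P(Q_z)$. These cubes have bounded overlap and diameter $O(2^{-i})$, and $i \leq j$. Hence \eqref{energies} gives
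    \[ \sum_z \nu_P(Q_z)^2 \lesssim 2^{-i n_2 s}\, \mathcal{I}_j(P) \leq 2^{-\delta n_2 s j/k}\, \mathcal{I}_j(P). \]
    McDiarmid's inequality now yields a constant $c_0 > 0$ such that, for large $j$,
    \begin{equation} \label{tail}
        \PP \Big( S_j(P,q) > 2 \cdot 2^{-2cj}\, \mathcal{I}_j(P)^{1/2} \Big) \leq \exp \big( -c_0 2^{s'j} \big).
    \end{equation}

    Restrict the entries of $P$ and the point $q$ to $2^{-(m+2)j}$-nets of $[0,1]^d$ and $B$ respectively. This leaves $\exp(O(j 2^{sj}))$ pairs $(P,q)$. Since $s' > s$, a union bound and the Borel--Cantelli lemma show that almost surely, for all large $j$, the event in \eqref{tail} occurs for none of these pairs.

    Finally, consider an arbitrary pair $(P,q)$, and move each of its points to the net. The functions $\phi_j$ and $\phi_{j+1}$ have Lipschitz constant $O(2^{(m+1)j})$, and $f$ has Lipschitz constant $O(1)$. So the values of $\Delta_j$ that enter \eqref{defS} change uniformly by $O(2^{-j})$. As $B$ is bounded, $S_j(P,q)$ also changes by $O(2^{-j})$. The energy changes by at most a bounded factor. We conclude that
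    \[ S_j(P,q) \lesssim 2^{-2cj}\, \mathcal{I}_j(P)^{1/2} + 2^{-j}. \]
    Since $\mathcal{I}_j(P) \gtrsim 1$, this implies \eqref{good} for large $j$.
\end{proof}

\section{Appendix: Justifying the Projection Theorem}

Here we prove Theorem \ref{projection}. As in \cite{GGW}, the method is to apply decoupling repeatedly at a large exponent, for moment curves of varying degree. We use the theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form.

Let $\kappa$ and $K$ be positive integers, and let $p \geq \kappa(\kappa+1)$. Let $F_1,\dots,F_K$ be Schwartz functions on $\RR^D$. Suppose there is a linear surjection $\RR^D \to \RR^\kappa$ which, for every $r$, maps the spectrum of $F_r$ into the $K^{-\kappa}$-neighborhood of the arc
\[ \{ (h,h^2,\dots,h^\kappa) : (r-1)/K \leq h \leq r/K \}. \]
Then for every $\varepsilon > 0$,
\begin{equation} \label{decoupling}
    \Big\| \sum_r F_r \Big\|_p^p \leq C_{p,\kappa,\varepsilon}\, K^{p - 1 - \kappa(\kappa+1)/2 + \varepsilon} \sum_r \| F_r \|_p^p.
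\end{equation}
For $D = \kappa$ and $p = \kappa(\kappa+1)$, this is $\ell^2$ decoupling, as formulated in \cite{GLYZ}, followed by H\"older's inequality. Larger $p$ follow by interpolation with the trivial bound at $p = \infty$. Larger $D$ follow by a linear change of variables and Fubini's theorem. With $\kappa = 0$, inequality \eqref{decoupling} is H\"older's inequality and needs no hypothesis.

\begin{lemma} \label{smoothing}
    Let $p = D(D-1)$, and fix a Schwartz function $\chi$ on $\RR^D$ with spectrum in the unit ball. Let $R \geq 1$. Let $g_t(u)$ be measurable on $[0,1] \times \RR^\ell$, with $|g_t| \lesssim 1$ and with the spectrum of each $g_t$ contained in $\{ R/2 \leq |\xi| \leq 2R \}$. Then for every $\varepsilon > 0$,
    \[ \Big\| \chi \int_0^1 g_t \circ \pi_t\, dt \Big\|_p^p \lesssim_\varepsilon R^{\ell - D + \varepsilon}. \]
\end{lemma}
\begin{proof}
    Fix a large integer $L$ and put $K = \lceil R^{1/L} \rceil$. Constants may depend on $L$, and we may assume that $R$ is large in terms of $L$. In particular, $R \leq K^L \leq 2R$.

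    We first localize in frequency. In each coordinate, take a smooth partition of unity adapted to $[-2,2]$ and to the dyadic intervals outside it, and subdivide each dyadic interval smoothly into $O(K^D)$ equal parts. The resulting multipliers have kernels bounded in $L^1$. This splits $g_t$ into $O((K^D \log R)^\ell) = O(K^{D^2})$ bounded pieces. At the cost of a factor $O(K^{pD^2})$, we may thus assume that every $g_t$ has spectrum in a single box
    \[ \{ \xi : |\xi_i - c_i| \leq K^{-D} |c_i| + 2 \text{ for } 0 \leq i < \ell \}, \]
    where $K^{L-1} \leq \max_i |c_i| \leq K^{L+1}$. For an interval $J \subset [0,1]$ put $F_J = \chi \int_J g_t \circ \pi_t\, dt$. This is a Schwartz function, and $\| F_J \|_p \lesssim |J|$.

    For $0 \leq a \leq L$, let $M_a = \max_i |c_i| K^{ai}$, and let $i(a)$ be an index attaining the maximum. Call $a$ \emph{regular} if $|c_i| K^{ai} \leq K^{-D} M_a$ for all $i \neq i(a)$. For two distinct indices with $c_i, c_{i'} \neq 0$, the ratio of $|c_i| K^{ai}$ to $|c_{i'}| K^{ai'}$ lies in $(K^{-D},K^D)$ for at most $2D$ values of $a$. So at most $D^3$ values of $a$ are irregular. Define
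    \[ u_j(a) = \log_K M_a - aj - D, \]
    and let $\kappa(a)$ be the number of $j$ with $i(a) < j < D$ and $u_j(a) > 0$. Since $u_j(a)$ decreases in $j$, these are the indices $i(a) + 1, \dots, i(a) + \kappa(a)$.

    Let $a < L$ be regular, and let $J = [t_0,t_0 + \delta]$ with $\delta = K^{-a}$. We claim that \eqref{decoupling} applies, with $\kappa = \kappa(a)$, to the functions $F_{J'}$, where $J'$ runs over the $K$ equal subintervals of $J$. Define $e_j(t) \in \RR^D$ by $e_j(t) \cdot x = p_x^{(j)}(t)$. The vectors $e_0(t),\dots,e_{D-1}(t)$ form a unipotent matrix with bounded entries, and Taylor's formula gives
    \[ e_i(t_0 + \delta h) = \sum_{j \geq i} \frac{(\delta h)^{j-i}}{(j-i)!}\, e_j(t_0). \]
    A point in the spectrum of $F_{J'}$ has the form $\sum_{i < \ell} \xi_i e_i(t_0 + \delta h) + O(1)$, with $\xi$ in the box and $t_0 + \delta h \in J'$. Let $\zeta_j$ be its coordinates in the basis $e_j(t_0)$. With $i = i(a)$ and $j > i$, regularity implies
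    \[ \zeta_j = c_i \frac{(\delta h)^{j-i}}{(j-i)!} + O(K^{-D} M_a \delta^j) + O(1). \]
    If $j \leq i + \kappa(a)$, then $|c_i| \delta^{j-i} = M_a \delta^j > K^D$, and so
    \[ \frac{(j-i)!}{c_i \delta^{j-i}}\, \zeta_j = h^{j-i} + O(K^{-D}). \]
    The left sides define a linear surjection onto $\RR^{\kappa(a)}$. Since $\kappa(a) \leq D-1$ and $K$ is large, the claim follows.

    Starting from $J = [0,1]$, apply the claim for each regular $a < L$, and apply H\"older's inequality for each irregular one. Put
    \[ G = \sum_{a < L} \frac{\kappa(a)(\kappa(a)+1)}{2}. \]
    The irregular values of $a$ contribute at most $D^5$ to $G$. Hence
    \begin{equation} \label{iterated}
        \| F_{[0,1]} \|_p^p \lesssim K^{L(p-1) + L\varepsilon + D^5 - G} \sum_{|J| = K^{-L}} \| F_J \|_p^p \lesssim K^{L\varepsilon + D^5 - G}.
    \end{equation}

    To bound $G$ from below, consider
    \[ V(a) = \sum_{j = \ell}^{D-1} \max(u_j(a),0). \]
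    The bounds on $\max_i |c_i|$ give $V(0) \geq (D - \ell)(L - 1 - D)$ and $V(L) = 0$. Since $M_{a+1} \geq K^{i(a)} M_a$, we have $u_j(a) - u_j(a+1) \leq j - i(a)$. Only the terms with $u_j(a) > 0$ can decrease, so
    \[ V(a) - V(a+1) \leq 1 + 2 + \dots + \kappa(a). \]
    Summing over $a$ gives $G \geq (D - \ell)(L - 1 - D)$. Insert this in \eqref{iterated} and restore the factor $K^{pD^2}$. The resulting bound is $O(R^{\ell - D + \varepsilon + C_D/L})$, where $C_D$ depends only on $D$. Since $\varepsilon$ and $L$ are arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{projection}]
    Choose $\alpha > \ell$ and a probability measure $\mu$ on $X$ with $\mu(B_r(x)) \lesssim r^\alpha$. Let $\mu_t$ be the image of $\mu$ under $\pi_t$. For dyadic $R \geq 1$, let $\Pi_R$ be a Littlewood--Paley projection on $\RR^\ell$ to $\{ R/2 \leq |\xi| \leq 2R \}$, with a real and even kernel. Put $g_t = \Pi_R (\operatorname{sgn} \Pi_R \mu_t)$. Choose $\chi$ as in Lemma \ref{smoothing} with $|\chi| \geq 1$ on $X$, and let $F = \chi \int_0^1 g_t \circ \pi_t\, dt$. Then
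    \[ \int_0^1 \| \Pi_R \mu_t \|_1\, dt = \int \int_0^1 g_t(\pi_t x)\, dt\, d\mu(x) \leq \| F \|_{L^p(\mu)}. \]
    The spectrum of $F$ lies in a ball of radius $O(R)$. So $F = F * \varphi_R$, where $\varphi_R(x) = R^D \varphi(Rx)$ for a fixed even Schwartz function $\varphi$. H\"older's inequality and Lemma \ref{smoothing} give
    \[ \| F \|_{L^p(\mu)}^p \lesssim \big\| \mu * |\varphi_R| \big\|_\infty \| F \|_p^p \lesssim R^{D - \alpha} R^{\ell - D + \varepsilon}. \]
    Take $\varepsilon < \alpha - \ell$. Then $\sum_R \| \Pi_R \mu_t \|_1 < \infty$ for almost every $t$. For such $t$, the probability measure $\mu_t$ is absolutely continuous. It is supported on $\pi_t(X)$, so $|\pi_t(X)| > 0$.
\end{proof}

\end{document}
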